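\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[authoryear]{natbib}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SoS}{\mathrm{SoS}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\op}{\mathrm{op}}

\title{\bf The Computational Price of Moving Beyond Sub-Gaussianity:\\ Sub-Exponential Moments Cannot Be Certified}
\author{Claude}
\date{Autonomous unpublished manuscript}

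\begin{document}
\maketitle

\begin{abstract}
Many rates in high dimensional statistics are unchanged when sub-Gaussian tails are relaxed to sub-Weibull tails. Efficient procedures with robust or high-confidence guarantees, however, typically need a \emph{certificate} that the moments of the data are bounded in every direction. Every sub-Gaussian distribution is known to have such a certificate, in the form of a sum of squares. We prove that this fails for sub-exponential distributions, already for the fourth moment.

For every fixed degree, we construct isotropic, jointly sub-exponential vectors in $\R^p$ for which the best sum-of-squares bound on the fourth moments is at least $(\log p)^c$. If only a fixed number of moments is required to be sub-Gaussian, the loss is at least $p^c$. These results are unconditional. Under the randomized exponential time hypothesis, no polynomial-time test distinguishes sub-exponential data from data having a direction whose variance comes almost entirely from a rare event, whatever the polynomial sample size. The same construction gives almost polynomial hardness of approximation for the $2\to4$ norm. Finally, in linear regression with contaminated responses, honest confidence balls of bounded radius exist for both sub-Gaussian and sub-exponential designs, but under the same hypothesis only the former can be computed in polynomial time.
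\end{abstract}

\section{Introduction and Motivation}

How much of high dimensional statistics depends on sub-Gaussian tails? \citet{KC22} studied this question for covariance estimation and linear regression. They found that the familiar rates persist for sub-Weibull data, up to a remainder that their Generalized Bernstein-Orlicz (GBO) norm makes explicit. The leading term of their operator norm bound (Theorem 4.3 there) is governed by fourth moments of linear combinations. For a random vector $X\in\R^p$, these are controlled by
\begin{equation}\label{eq:kappa}
\kappa(X):=\sup_{\|v\|_2=1}\E(v^\top X)^4 .
\end{equation}
If computation is ignored, a bound on $\kappa(X)$ is all that is needed: the covariance matrix can then be estimated with fully sub-Gaussian deviations \citep{OR24,AZ24}.

Once computation matters, it makes a difference whether a bound on \eqref{eq:kappa} can be \emph{verified}. Two examples show how this need arises.
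\begin{enumerate}[--]
\item A robust estimator discards a few observations so that the rest look light-tailed in every direction. It must recognize when this has been achieved. The polynomial-time estimators of \citet{HL18}, \citet{KSS18}, \citet{KKM18} and \citet{CHKRT20} therefore assume that the relevant moment bounds have sum-of-squares proofs.
\item In regression with a few corrupted responses, a short confidence set is justified only if no direction of the design is supported by a handful of rows. A procedure that is valid for every design has to rule this out from the data.
\end{enumerate}
For sub-Gaussian data both problems were solved by \citet{DHPT25}, who proved that \emph{every} sub-Gaussian distribution has dimension-free sum-of-squares bounds on its moments. The sub-exponential case was left open. Together with the statistical results above, a positive answer would have shown that sub-Gaussianity can be relaxed at no essential cost. We show that the answer is negative.

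\subsection{Our Contributions}

\paragraph{A Construction of Sub-Exponential Vectors.}
We project a tensor product of independent sign vectors onto a subspace built from a graph. If the graph has no large independent set, every linear combination of the projected vector has sub-exponential tails, with constants that do not depend on the number of factors. If it has one, some linear combination is close to a product of many independent variables and is very heavy-tailed. The two ingredients are a separation of scales between the factors (Theorem \ref{thm:moments}) and an exponential stable rank bound, proved by an entropy argument (Theorem \ref{thm:rank}).

\paragraph{Statistical Consequences.}
We apply the construction to three problems. In each, the sub-exponential part of the tail may carry an arbitrarily small positive coefficient.
\begin{enumerate}[1.]
\item \emph{Sum-of-Squares Certificates.} There are isotropic vectors with joint sub-exponential norm bounded by an absolute constant, for which proofs of degree $D$ cannot bound $\kappa(X)$ by less than $\frac14(\log p)^{c/\log D}$. Under a fixed number of sub-Gaussian moments the loss is a power of $p$ (Theorem \ref{thm:sos}).
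\item \emph{Stability of the Covariance Matrix.} Under the randomized exponential time hypothesis, the obstruction applies to all polynomial-time algorithms. None can distinguish sub-exponential data from data whose covariance matrix becomes nearly singular when a small part of the population is removed (Theorem \ref{thm:test}).
\item \emph{Honest Inference in Linear Regression.} Under the same hypothesis, no polynomial-time honest confidence ball has bounded radius on all sub-exponential designs. This becomes possible if the designs are sub-Gaussian, or if the running time is unrestricted (Theorem \ref{thm:reg}).
\end{enumerate}
The closest earlier lower bounds are those of \citet{BBHKSZ12}, \citet{HNW19} and \citet{HL19}. They control only finitely many moments of the light-tailed instances. We compare with them in Remarks \ref{rem:sos} and \ref{rem:hard}.

\subsection{Organization}
Section \ref{sec:def} defines the classes of distributions and the certificates. Section \ref{sec:constr} gives the construction, and Section \ref{sec:appl} its three applications. Section \ref{sec:concl} states what remains open. The results of Sections \ref{sec:constr} and \ref{sec:appl} are proved in Appendices \ref{app:constr} and \ref{app:appl}.

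\section{Tail Classes and Moment Certificates}\label{sec:def}

For a random variable $W$, write $\|W\|_q=(\E|W|^q)^{1/q}$. For vectors and arrays, $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ are Euclidean. For matrices, $\|\cdot\|_{\op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms. A random vector is \emph{isotropic} if $\E XX^\top=I_p$. A \emph{sign} is a uniform random element of $\{-1,1\}$.

\begin{defi}[Tail Classes]
The following classes consist of laws of symmetric isotropic vectors $X\in\R^p$.
\begin{enumerate}[(a)]
\item $\cW_p(\alpha,L)$: $\ \|v^\top X\|_q\le 2\sqrt q+Lq^{1/\alpha}$ for all unit $v$ and all $q\ge2$.
\item $\cM_p(Q)$: $\ \|v^\top X\|_q\le 3\sqrt q$ for all unit $v$ and all $2\le q\le Q$.
\item $\cF_p(\epsilon)$: $\ \E|v^\top X|\le\epsilon$ for some unit $v$.
\end{enumerate}
\end{defi}

For $\alpha\ge1$, condition (a) bounds the GBO norm $\|v^\top X\|_{\Psi_{\alpha,L}}$ by an absolute constant; see Proposition A.4 of \citet{KC22}. Thus $\cW_p(1,0)$ is a jointly sub-Gaussian class, and $\cW_p(1,L)$ with $0<L\le1$ is a jointly sub-exponential class. On these classes $\kappa(X)$ is bounded by an absolute constant.

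The laws in $\cF_p(\epsilon)$ are \emph{fragile}. Although $v^\top X$ has variance one, it is at most $\sqrt\epsilon$ in absolute value outside an event of probability at most $\sqrt\epsilon$. H\"older's inequality in the form
\begin{equation}\label{eq:holder}
(\E W^2)^3\le(\E|W|)^2\,\E W^4
\end{equation}
shows that $\kappa(X)\ge\epsilon^{-2}$ for such laws.

\begin{defi}[Sum-of-Squares Bound]
For even $D\ge4$, let $\SoS_D(X)$ be the infimum of all $\kappa$ for which there is a polynomial identity
\begin{equation}\label{eq:cert}
\kappa-\E(v^\top X)^4=\sum_i g_i(v)^2+(\|v\|_2^2-1)\,g_0(v),\qquad v\in\R^p,
\end{equation}
with $\deg g_i\le D/2$ for $i\ge1$ and $\deg g_0\le D-2$.
\end{defi}

Clearly $\kappa(X)\le\SoS_D(X)$. For fixed $D$, the latter is the value of a semidefinite program of polynomial size. The benchmark for our results is the fourth-moment case of the following theorem's source.

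\begin{thm}[\citealp{DHPT25}]\label{thm:dhpt}
There is an absolute constant $C_0$ such that, for every $p$ and every law in $\cW_p(1,0)$, the polynomial $C_0\|v\|_2^4-\E(v^\top X)^4$ is a sum of squares. In particular, $\SoS_4(X)\le C_0$.
\end{thm}

\paragraph{The Computational Model.}
A \emph{polynomial-time procedure} is a randomized algorithm that receives $n=p^{O(1)}$ observations, reads as many of their digits as it needs, and stops in time $p^{O(1)}$. A test \emph{distinguishes} two classes if, for all large $p$, it errs with probability at most $1/3$ on i.i.d.\ data from any law in either class. By \emph{ETH} we mean the randomized exponential time hypothesis: no bounded-error randomized algorithm decides satisfiability of 3-CNF formulas with $s$ clauses in time $2^{o(s)}$; see \citet{IPZ01}.

\section{Sub-Exponential Vectors from Subspaces of Arrays}\label{sec:constr}

Consider real arrays $v(i_1,\ldots,i_k,i_0)$ of format $m_1\times\cdots\times m_k\times m_0$. Let $h_j\in\{-1,1\}^{m_j}$, $0\le j\le k$, consist of independent signs, and put
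\[
Z:=h_1\otimes\cdots\otimes h_k\otimes h_0 .
\]
For a subspace $V$ of arrays and $p\ge\dim V$, define $X(V,p)\in\R^p$ as follows. Its first coordinates are $\langle Z,e\rangle$, with $e$ running over an orthonormal basis of $V$. The remaining coordinates are further independent signs. Since $Z$ is symmetric and isotropic, so is $X(V,p)$.

\begin{defi}[Spread Subspaces]
For $1\le j\le k$, a \emph{$j$-slice} of an array is an $m_j\times m_0$ matrix obtained by fixing all indices except $i_j$ and $i_0$. Given $\eta_1,\ldots,\eta_k\in(0,1]$, the subspace $V$ is \emph{$(\eta_1,\ldots,\eta_k)$-spread} if, for each $j$, every linear combination $A$ of $j$-slices of elements of $V$ satisfies $\|A\|_{\op}\le\eta_j\|A\|_F$.
\end{defi}

\begin{thm}[Tails of the Projected Vector]\label{thm:moments}
Let $V$ be $(\eta_1,\ldots,\eta_k)$-spread and let $X=X(V,p)$. For all unit $v$ and $q\ge2$,
\begin{equation}\label{eq:moments}
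\|v^\top X\|_q\le\sqrt q\,\Big\{1+\prod_{j=1}^k\Big(1+2\eta_j\sqrt{\min\{q,m_j\}}\Big)\Big\}.
\end{equation}
Suppose further that, for some $0\le\beta\le1/2$ and $L>0$,
\begin{equation}\label{eq:scales}
m_j\ge36\quad\text{and}\quad 4\eta_j\,m_1\cdots m_{j-1}\,m_j^{\beta}\le L\qquad\text{for all }1\le j\le k.
\end{equation}
Then $\|v^\top X\|_q\le2\sqrt q+Lq^{1-\beta}$, whatever the value of $k$.
\end{thm}

\begin{rem}[Separation of Scales]
A polynomial of degree $k+1$ in independent signs is in general only sub-Weibull of order $2/(k+1)$. The $j$th factor in \eqref{eq:moments}, however, grows with $q$ only between $\eta_j^{-2}$ and $m_j$. Under \eqref{eq:scales}, each factor has stopped growing long before the next one starts.
\end{rem}

We need spread subspaces that are hard to tell apart from subspaces containing a product array. Let $G$ be a graph on $[N]=\{1,\ldots,N\}$, and let $\iota(G)$ be the largest size of an independent set in $G$. For $0<\theta\le1/2$ and $T\subseteq[N]$, put
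\[
w(T):=\{\theta/(1-\theta)\}^{|T|/2}.
\]

\begin{thm}[Stable Rank of Union Matrices]\label{thm:rank}
Let $0<\gamma\le1$, let $u\ge(1+\gamma)\,\theta\,\iota(G)$, and let $\ell$ be an integer with $1\le\ell\le\gamma u/14$. Let $F$ be a real function on the subsets of $[N]$ that vanishes except on independent sets of size at least $u$. Then the matrix
\[
A(S,T):=w(T)\,F(S\cup T),\qquad S,T\subseteq[N],\quad |S|=\ell,
\]
satisfies $\|A\|_{\op}\le\exp(-\gamma^2\theta\ell/200)\,\|A\|_F$.
\end{thm}

\paragraph{The Subspace of a Graph.}
Fix $0<\gamma<1$ and $0<\theta\le1/2$. A \emph{block} consists of a graph $G$ on $[N]$, an integer $M\le N$, and positive integers $\ell_1,\ldots,\ell_k$ with
\begin{equation}\label{eq:budget}
\ell_1+\cdots+\ell_k\le\gamma\theta M/60 .
\end{equation}
Call $U\subseteq[N]$ \emph{admissible} if $(1-\gamma/4)\theta M\le|U|\le2\theta M$. The subspace $V$ of the block consists of all arrays
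\begin{equation}\label{eq:V}
v(S_1,\ldots,S_k,T)=w(T)\,F(S_1\cup\cdots\cup S_k\cup T),\qquad |S_j|=\ell_j,\quad |T|\le2\theta M,
\end{equation}
where $F$ is supported on admissible independent sets. Thus $m_j=\binom N{\ell_j}$ and $\dim V\le2^N$.

For any $I\subseteq[N]$, let $v_I$ be the array \eqref{eq:V} with $F(U)=\omega\,\one\{U\subseteq I,\ U\text{ admissible}\}$. The constant $\omega>0$ does not depend on $I$, and is chosen so that $\|v_I\|_2=1$ when $|I|=M$. If $I$ is independent, then $v_I\in V$.

We also combine several blocks with the same $\gamma$ and $\theta$. Their \emph{product} is the tensor product of their subspaces, with the last indices of all blocks merged into one index $i_0$. In that case $k$ denotes the total number of remaining indices, and $v_{\mathbf I}:=\bigotimes_b v_{I_b}$ for $\mathbf I=(I_b)_b$.

\begin{prop}\label{prop:blocks}
Let $V$ be the product of one or more blocks, with graphs $G_b$ and integers $M_b$.
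\begin{enumerate}[(a)]
\item If $\iota(G_b)\le(1-\gamma)M_b$ for every $b$, then $V$ is spread with $\eta_j=\exp(-\gamma^2\theta\ell_j/800)$.
\item Suppose that every $M_b$ exceeds a suitable absolute constant and that
\begin{equation}\label{eq:error}
\sum_b2\exp(-\gamma^2\theta M_b/96)\le0.9^k .
\end{equation}
Then, for any sets with $|I_b|=M_b$, independent or not,
\[
\E|\langle Z,v_{\mathbf I}\rangle|\le2\cdot0.9^k\qquad\text{and}\qquad\E\langle Z,v_{\mathbf I}\rangle^4\ge1.2^k/4 .
\]
\end{enumerate}
\end{prop}

\begin{rem}[Origins of the Construction]
Projecting a product of independent vectors onto a subspace, so that fourth moments detect product arrays, is an idea of \citet{BBHKSZ12}, who build on \citet{HM13}. Enforcing a large support through collisions between random subsets goes back to \citet{ABDFS09} and \citet{CD10}. The chain rule argument for Theorem \ref{thm:rank} is in the spirit of \citet{BH17}, and one step adapts the probabilistic proof of the Caro--Wei bound \citep{AS16}. The new points are the separation of scales and the exponent $\theta\ell$ in Theorem \ref{thm:rank}, which is strong enough for \eqref{eq:scales} to hold at many scales simultaneously.
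\end{rem}

\section{Applications in High Dimensional Statistics}\label{sec:appl}

\paragraph{Outline.}
Section \ref{sec:sos} contains the unconditional lower bounds. Section \ref{sec:test} treats arbitrary polynomial-time tests, and Section \ref{sec:reg} treats confidence sets in regression.

\subsection{Sum-of-Squares Certificates}\label{sec:sos}

\begin{thm}[Failure of Certifiability]\label{thm:sos}
\leavevmode
\begin{enumerate}[(a)]
\item \emph{(Sub-Exponential Case).} There is an absolute constant $c>0$ such that the following holds for all large $p$ and all even $D$ with $4\le D\le(\log p)^{1/10}$. Put $\alpha=1+c/D^2$ and $L=\exp\{-(\log p)^{1/4}\}$. Some law in $\cW_p(\alpha,L)\subseteq\cW_p(1,L)$ satisfies
\[
\SoS_D(X)\ge\tfrac14(\log p)^{c/\log D}.
\]
\item \emph{(Finitely Many Moments).} For every even $D\ge4$ and every $Q\ge4$ there is $c_{D,Q}>0$ such that, for all large $p$, some law in $\cM_p(Q)$ satisfies $\SoS_D(X)\ge p^{c_{D,Q}}$.
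\end{enumerate}
\end{thm}

\begin{rem}[Comparison with Existing Results]\label{rem:sos}
The bound in (a) diverges whenever $D=(\log p)^{o(1)}$. It does so although all moments of order up to $L^{-2}$, which exceeds every power of $\log p$, are sub-Gaussian. At $L=0$, Theorem \ref{thm:dhpt} gives a constant bound with $D=4$. Constant-factor sum-of-squares gaps for the $2\to4$ norm, at nearly logarithmic degree, were obtained by \citet{HNW19}. Those gaps do not contradict dimension-free certifiability of a fixed sub-exponential class.
\end{rem}

\begin{rem}[Convex Domination]\label{rem:cx}
Theorem \ref{thm:dhpt} is proved by comparing sub-Gaussian vectors with Gaussian ones. The lower bound in (a) also holds for every $Y$ with finite fourth moments that dominates $X$ in the convex order; see Lemma \ref{lem:transfer}. Hence no family of laws with uniformly bounded $\SoS_D$ can play the role of the Gaussian law for sub-exponential vectors.
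\end{rem}

\subsection{Stability of the Covariance Matrix}\label{sec:test}

For a sub-exponential law, removing a rare event hardly changes the covariance matrix. For a fragile law it can make the matrix nearly singular. We ask whether data can tell the two situations apart.

\begin{thm}[Testing for Fragility]\label{thm:test}
There are absolute constants $\epsilon_0,C>0$ with the following properties.
\begin{enumerate}[(a)]
\item A polynomial-time test distinguishes $\cW_p(1,0)$ from $\cF_p(\epsilon_0)$. If time is unrestricted, a test with $p^5$ observations distinguishes $\cW_p(1,1)\cup\cM_p(8)$ from $\cF_p(\epsilon_0)$.
\item Under ETH, for all fixed $L,\epsilon>0$, no polynomial-time test distinguishes $\cW_p(1,L)$ from $\cF_p(\epsilon)$.
\item Under ETH, for every fixed $Q$, no polynomial-time test distinguishes $\cM_p(Q)$ from $\cF_p(\epsilon_p)$, where $\epsilon_p:=p^{-1/(\log\log p)^C}$.
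\item Under ETH, no polynomial-time algorithm approximates $\|\mathbf X\|_{2\to4}:=\sup_{\|v\|_2=1}\|\mathbf Xv\|_{\ell_4}$ within a factor $\epsilon_p^{-1/5}$ for all $p^5\times p$ matrices $\mathbf X$.
\end{enumerate}
\end{thm}

\begin{rem}[Comparison with Existing Results]\label{rem:hard}
\citet{HL19} proved hardness of certifying a fixed number of moments under the small-set expansion hypothesis. Part (b) controls all moments and rests on ETH instead. The reduction of \citet{BBHKSZ12} rules out approximation factors $\exp\{(\log p)^{1/2-\delta}\}$ for the $2\to4$ norm under ETH. Part (d) raises this to an almost polynomial factor. Unlike sample size gaps for Gaussian designs \citep{CO22}, the obstruction here persists for every polynomial $n$.
\end{rem}

\subsection{Honest Inference in Linear Regression}\label{sec:reg}

Fix a contamination level $\epsilon>0$ and consider
\[
Y_i=X_i^\top\beta_0+\varepsilon_i+o_i,\qquad 1\le i\le n.
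\]
Given the design, the $\varepsilon_i$ are i.i.d.\ $N(0,1)$. At most $\epsilon n$ of the $o_i$ are nonzero. They may depend arbitrarily on the design, the errors and auxiliary randomness.

A procedure returns a center $\hat\beta$ and a radius $\hat r\in[0,\infty]$. It is \emph{honest} if
\[
\Prob(\|\hat\beta-\beta_0\|_2\le\hat r)\ge0.95
\]
for every fixed design, every $\beta_0$ and every contamination. It is \emph{informative} on a class of laws if there are $R<\infty$ and a polynomial sample size $n(p)$ with the following property. For all large $p$, if the $X_i$ are i.i.d.\ from a law in the class, then $\Prob(\hat r\le R)\ge0.95$ for every $\beta_0$ and every contamination.

\begin{thm}[Confidence Balls under Contamination]\label{thm:reg}
There is an absolute constant $\epsilon_1>0$ such that the following holds for all $0<\epsilon\le\epsilon_1$ and $0<L\le1$.
\begin{enumerate}[(a)]
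\item Some honest polynomial-time procedure is informative on $\cW_p(1,0)$.
\item Some honest procedure is informative on $\cW_p(1,L)$.
\item Under ETH, no honest polynomial-time procedure is informative on $\cW_p(1,L)$.
\end{enumerate}
\end{thm}

\begin{rem}[Estimation versus Inference]
The center in (a) and (b) is the least absolute deviations estimator, which is a linear program. Thus an estimate with bounded error is easy to compute for sub-exponential designs. The hard task is to attach to it an honest error bound of any dimension-free size.
\end{rem}

\section{Conclusions and Future Work}\label{sec:concl}

Sub-Gaussian and sub-exponential tails often lead to the same statistical rates, but they differ in what can be verified efficiently. In terms of the GBO norm $\Psi_{1,L}$, efficient certification is possible at $L=0$ and, under ETH, at no fixed $L>0$.

Three questions are not settled here. First, Theorem \ref{thm:sos} reaches sub-Weibull orders slightly above one, but leaves most of the range $1<\alpha<2$ open. Second, we do not know whether the worst loss for sub-exponential laws is polylogarithmic in $p$ or larger. Third, our lower bounds concern certificates, tests and confidence sets. They do not exclude efficient robust \emph{point} estimators that succeed without certifying anything.

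\appendix

\section{Proofs of All Results in Section \ref{sec:constr}}\label{app:constr}

We use the following fact twice. If matrices $A_1,\ldots,A_r$ have the same rows and satisfy $\|A_s\|_{\op}\le\eta\|A_s\|_F$, then so does their \emph{concatenation} $A=[A_1\ \cdots\ A_r]$. Indeed, $\|x^\top A\|_2^2=\sum_s\|x^\top A_s\|_2^2\le\eta^2\|A\|_F^2$ for every unit $x$.

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Let $A$ have $m$ rows, let $h$ consist of $m$ independent signs, and put $f=\|h^\top A\|_2$. This is a convex, $\|A\|_{\op}$-Lipschitz function of $h$. By Theorem 6.10 of \citet{BLM13},
\[
\Prob(f>\E f+t)\le\exp\{-t^2/(8\|A\|_{\op}^2)\},\qquad t>0.
\]
Integrating, and using $\Gamma(q/2+1)\le(q/2)^{q/2}$, gives $\|(f-\E f)_+\|_q\le2\sqrt q\,\|A\|_{\op}$ for $q\ge2$. Also $\E f\le\|A\|_F$ and $f\le\sqrt m\,\|A\|_{\op}$. Hence
\begin{equation}\label{eq:onestep}
\|f\|_q\le\|A\|_F+2\sqrt{\min\{q,m\}}\,\|A\|_{\op}.
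\end{equation}

Take $v\in V$. Put $v^{(0)}=v$, and let $v^{(j)}$ be the contraction of $v^{(j-1)}$ with $h_j$ in the index $i_j$. Given $h_1,\ldots,h_{j-1}$, regard $v^{(j-1)}$ as a matrix with rows indexed by $i_j$. It is a concatenation of linear combinations of $j$-slices of $v$, so its operator norm is at most $\eta_j\|v^{(j-1)}\|_2$. With $x_j:=2\eta_j\sqrt{\min\{q,m_j\}}$, inequality \eqref{eq:onestep} gives
\[
\E\big[\|v^{(j)}\|_2^q\mid h_1,\ldots,h_{j-1}\big]\le(1+x_j)^q\,\|v^{(j-1)}\|_2^q .
\]
Since $\langle Z,v\rangle=\langle h_0,v^{(k)}\rangle$, Khintchine's inequality yields $\|\langle Z,v\rangle\|_q\le\sqrt q\,\|v\|_2\prod_j(1+x_j)$. The additional coordinates of $X(V,p)$ contribute at most $\sqrt q$. This proves \eqref{eq:moments}.

Under \eqref{eq:scales} we have $1+x_i\le3\sqrt{m_i}\le m_i/2$ and $x_j\le2\eta_jm_j^\beta q^{1/2-\beta}$. Therefore
\[
\prod_{j=1}^k(1+x_j)=1+\sum_{j=1}^kx_j\prod_{i<j}(1+x_i)\le1+Lq^{1/2-\beta}\sum_{j=1}^k2^{-j}\le1+Lq^{1/2-\beta}.\qedhere
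\]
\end{proof}

For $T\subseteq[N]$, let $\overline T$ consist of $T$ and all neighbors in $G$ of its elements.

\begin{lem}\label{lem:greedy}
Let $T$ be a random independent set of $G$, let $t_x=\Prob(x\in T)$, and let $(\rho_x)$ be a probability vector on $[N]$. Then
\[
\Big(\sum_x\sqrt{\rho_xt_x}\Big)^2\le\iota(G)\sum_x\rho_x\,\Prob(x\in\overline T).
\]
\end{lem}

\begin{proof}
Put $\bar t_x=\Prob(x\in\overline T)\ge t_x$, and ignore vertices with $\bar t_x=0$. Let $T_1,T_2,\ldots$ be independent copies of $T$. Let $r(x)$ be the first $r$ with $x\in\overline{T_r}$, and set $J=\{x:x\in T_{r(x)}\}$.

If two adjacent vertices $x,y$ were in $J$, then $r(y)\le r(x)$ and $r(x)\le r(y)$. Both would then lie in the same $T_r$, which is impossible. So $J$ is independent, and $\sum_xt_x/\bar t_x=\E|J|\le\iota(G)$. The claim follows by applying Cauchy--Schwarz to $\sum_x\sqrt{t_x/\bar t_x}\sqrt{\rho_x\bar t_x}$.
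\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
We may assume $F\ne0$, so that $u\le\iota:=\iota(G)$. Replacing $F$ by $|F|$ preserves $\|A\|_F$ and does not decrease $\|A\|_{\op}$. So assume $F\ge0$ and $\|A\|_F=1$. Put $\eta=\|A\|_{\op}$ and $\delta=2\log(1/\eta)/\ell$. We must show that $\delta\ge\gamma^2\theta/100$.

\smallskip\noindent\emph{Step 1: Passing to entropy.}
Choose nonnegative unit vectors $a,b$ with $\sum A(S,T)a_Sb_T=\eta$. Define two probability laws on pairs $(S,T)$ by
\[
\nu(S,T)=A(S,T)^2,\qquad\tau(S,T)=A(S,T)\,a_Sb_T/\eta .
\]
Since $\tau^2=\nu\cdot(a^2\otimes b^2)/\eta^2$, we have $\KL(\tau\|\nu)+\KL(\tau\|a^2\otimes b^2)=2\log(1/\eta)$. The second divergence is at least the mutual information of $S$ and $T$ under $\tau$. Thus
\begin{equation}\label{eq:entropy}
\KL(\tau\|\nu)+I_\tau(S;T)\le\ell\delta .
\end{equation}

Under both laws, list $S$ in uniformly random order as $\xi=(\xi_1,\ldots,\xi_\ell)$. This changes neither term in \eqref{eq:entropy}. Put $U=S\cup T$ and $B_i=\one\{\xi_i\in T\}$. The triple $(U,\xi,B)$ and the pair $(\xi,T)$ determine each other, and $|T|=|U|-\ell+\sum_iB_i$. By the form of $A$, the following holds under $\nu$. Given $U$, the list $\xi$ is a uniform sample without replacement from $U$. Given $(U,\xi)$, the $B_i$ are i.i.d.\ Bernoulli$(\theta)$.

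From now on, all probabilities refer to $\tau$. Note that $U$ is always an independent set of size at least $u$. Write $\theta_i=\Prob(B_i=1)$, write $\kl$ for the divergence between Bernoulli laws, and put
\[
d_i=\E\,\KL\big(\mathrm{Law}(\xi_i\mid U,\xi_{<i})\,\big\|\,\mathrm{Unif}(U\setminus\xi_{<i})\big).
\]
The chain rules for divergence and mutual information, together with convexity of $\kl$, turn \eqref{eq:entropy} into
\[
\sum_{i=1}^\ell\big\{d_i+\kl(\theta_i\|\theta)+I(\xi_i;T\mid\xi_{<i})\big\}\le\ell\delta .
\]
Fix an index $i$ for which all three terms are at most $\delta$, and put $H=\xi_{<i}$. Given $H$, let $\xi'$ have the law of $\xi_i$ and be independent of $T$. We bound $\pi:=\Prob(\xi'\in\overline T)$ from both sides.

\smallskip\noindent\emph{Step 2: Upper bound on $\pi$.}
Since $U$ is independent, $\xi_i\in\overline T$ holds exactly when $\xi_i\in T$. The quantity $I(\xi_i;T\mid H)$ is the divergence of the law of $(H,T,\xi_i)$ from that of $(H,T,\xi')$. By data processing, $\kl(\theta_i\|\pi)\le\delta$. Using $\kl(x\|y)\ge(\sqrt x-\sqrt y)^2$ twice, we get
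\begin{equation}\label{eq:upper}
\sqrt\pi\le\sqrt\theta+2\sqrt\delta .
\end{equation}

\smallskip\noindent\emph{Step 3: Lower bound on $\pi$.}
Define $\rho_x=\Prob(\xi_i=x\mid H)$, $t_x=\Prob(x\in T\mid H)$, and
\[
\mu_x=\E\Big[\frac{\one\{x\in U\setminus H\}}{|U\setminus H|}\,\Big|\,H\Big],\qquad
\mu'_x=\E\Big[\frac{\one\{x\in U\setminus S\}}{|U|}\,\Big|\,H\Big].
\]
Then $\mu'_x\le\mu_x$ and $\sum_x\mu'_x\ge1-\ell/u$. Also $t_x\ge u\mu'_x$, because $U\setminus S\subseteq T$. Let $\Delta=\sum_x(\mu_x-\rho_x)_+$ be the total variation distance between $\mu$ and $\rho$. Convexity and Pinsker's inequality give $\E\Delta\le\sqrt{d_i/2}\le\sqrt\delta$. Moreover,
\[
\sum_x\sqrt{\rho_xt_x}\ge\sqrt u\sum_x\min\{\rho_x,\mu'_x\}\ge\sqrt u\,(1-\ell/u-\Delta).
\]
Apply Lemma \ref{lem:greedy} conditionally on $H$, take square roots, and average using Jensen's inequality. Since $u\le\iota$, this gives
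\begin{equation}\label{eq:lower}
\sqrt\pi\ge\sqrt{u/\iota}\,\big(1-\ell/u-\sqrt\delta\big)\ge\sqrt{(1+\gamma)\theta}\,(1-\gamma/14)-\sqrt\delta .
\end{equation}

For $0<\gamma\le1$ we have $\sqrt{1+\gamma}\,(1-\gamma/14)\ge(1+0.4\gamma)(1-\gamma/14)\ge1+0.3\gamma$. Hence \eqref{eq:upper} and \eqref{eq:lower} give $3\sqrt\delta\ge0.3\gamma\sqrt\theta$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:blocks}]
(a) First consider one block, and put $u=(1-\gamma/2)\theta M$. A $j$-slice of \eqref{eq:V} has the form $w(T)F'(S_j\cup T)$, where $F'(U)=F(U\cup\bigcup_{i\ne j}S_i)$. By \eqref{eq:budget}, $F'$ is supported on independent sets of size between $u$ and $2\theta M$. Linear combinations of slices have the same form, and the omitted columns $|T|>2\theta M$ would be zero. Further,
\[
u\ge(1+\gamma/2)(1-\gamma)\theta M\ge(1+\gamma/2)\,\theta\,\iota(G),\qquad\ell_j\le\gamma\theta M/60\le\gamma u/28 .
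\]
So Theorem \ref{thm:rank} applies with $\gamma/2$ in place of $\gamma$, and gives the stated $\eta_j$.

In a product of blocks, a linear combination of $j$-slices is a concatenation of linear combinations of $j$-slices of the block containing the index $j$. The same bound therefore holds.

(b) For one block with $|I|=M$, define
\[
v^\circ(S_1,\ldots,S_k,T)=\one\{T\subseteq I\}\big\{\theta^{|T|}(1-\theta)^{M-|T|}\big\}^{1/2}\prod_j\one\{S_j\subseteq I\}\binom M{\ell_j}^{-1/2}.
\]
Here we temporarily allow all $T\subseteq[N]$, extending $v_I$ by zeros and $h_0$ by new signs. The array $v^\circ$ is a unit product array. Under the law $(v^\circ)^2$, the size $|T|$ is binomial$(M,\theta)$.

By \eqref{eq:budget}, the union $S_1\cup\cdots\cup S_k\cup T$ is admissible whenever $\big||T|-\theta M\big|\le\gamma\theta M/4$. By Chernoff's bound, it is inadmissible with probability $\zeta\le2\exp(-\gamma^2\theta M/48)$. Now $v_I$ is the normalized restriction of $v^\circ$ to admissible unions, so
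\[
\|v_I-v^\circ\|_2^2=2-2\sqrt{1-\zeta}\le2\zeta\le4\exp(-\gamma^2\theta M/48).
\]
For several blocks, the triangle inequality and \eqref{eq:error} give $\|v_{\mathbf I}-\bigotimes_bv_b^\circ\|_2\le0.9^k$.

The variable $\langle Z,\bigotimes_bv_b^\circ\rangle$ is a product of $k+1$ independent factors of variance one. Each of the first $k$ is a normalized sum of at least $\min_bM_b$ signs. As the number of signs grows, its first absolute moment tends to $\sqrt{2/\pi}<0.9$. So the product has first absolute moment at most $0.9^k$. Since $Z$ is isotropic, $\E|\langle Z,v_{\mathbf I}\rangle|\le2\cdot0.9^k$. The fourth moment bound follows from \eqref{eq:holder} and $0.9^{-2}\ge1.2$.
\end{proof}

\section{Proofs of All Results in Section \ref{sec:appl}}\label{app:appl}

\subsection{Proofs of the Results in Section \ref{sec:sos}}

We use the following standard lower bound. The degree of a function on a cube $\{-1,1\}^r$ is the degree of its multilinear expansion.

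\begin{thm}[\citealp{Gri01,Sch08}]\label{thm:xor}
There is an absolute constant $c_0\in(0,1)$ such that, for every large $M$, there is a system of $M$ equations $z_iz_jz_l=\pm1$, each in three distinct variables, with the following properties. The number $\sigma(z)$ of satisfied equations is at most $2M/3$ at every point $z$ of the cube. Yet there is a linear functional $\pE$ on the functions of degree at most $c_0M$ such that $\pE1=1$ and
\[
\pE f^2\ge0\ \text{ if }\deg f\le c_0M/2,\qquad\pE[(\sigma-M)f]=0\ \text{ if }\deg f\le c_0M-3 .
\]
\end{thm}

Following \citet{FGLSS96}, form a graph with $N=4M$ vertices. A vertex is an equation together with a satisfying assignment of its three variables. Two vertices are adjacent if their assignments disagree on some variable. Then $\iota(G)=\max_z\sigma(z)\le2M/3$. We call this the \emph{parity graph of order $M$}. The set $I(z)$ of vertices consistent with $z$ is independent and has size $\sigma(z)$. For each vertex $x$, the function $z\mapsto\one\{x\in I(z)\}$ has degree three.

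\begin{lem}\label{lem:transfer}
Let $\gamma=1/3$ and $\theta=c_0/(6D)$. Let $V$ be a product of blocks on parity graphs of orders $M_b$, satisfying the hypotheses of Proposition \ref{prop:blocks}(b). Let $X=X(V,p)$. Then $\SoS_D(Y)\ge1.2^k/4$ for $Y=X$, and for every $Y$ with finite fourth moments that dominates $X$ in the convex order.
\end{lem}

\begin{proof}
Give each block its own variables $z^b$. Let $\pE$ be the tensor product of the functionals of Theorem \ref{thm:xor}. It is defined on functions of degree at most $c_0M_b$ in each $z^b$. It is nonnegative on squares of functions of at most half these degrees, because a tensor product of positive semidefinite matrices is positive semidefinite.

Each entry of $v_{\mathbf I}$ is a polynomial of degree at most $2\theta M_b$ in the indicator vector of $I_b$. The functions $\|v_{\mathbf I}\|_2^2$ and $\E\langle Z,v_{\mathbf I}\rangle^4$ do not involve the edges, and are invariant under permutations of the vertices within each block. A symmetric multilinear polynomial in $0$--$1$ variables is a polynomial of no larger degree in their sum. Hence
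\[
\|v_{\mathbf I}\|_2^2=P_2\big((|I_b|)_b\big),\qquad\E\langle Z,v_{\mathbf I}\rangle^4=P_4\big((|I_b|)_b\big),
\]
where $P_2$ and $P_4$ have degrees at most $4\theta M_b$ and $8\theta M_b$ in their $b$th variable. Put $\mathbf M=(M_b)_b$. Then $P_2(\mathbf M)=1$, and $P_4(\mathbf M)\ge1.2^k/4$ by Proposition \ref{prop:blocks}(b).

Now take $I_b=I(z^b)$. These sets are independent, so $v_{\mathbf I}\in V$. Let $v(z)\in\R^p$ be its coordinate vector, padded with zeros. Its entries have degree at most $6\theta M_b=c_0M_b/D$ in $z^b$. With $\boldsymbol\sigma=(\sigma_b(z^b))_b$,
\[
\|v(z)\|_2^2=P_2(\boldsymbol\sigma),\qquad\E(v(z)^\top X)^4=P_4(\boldsymbol\sigma).
\]
For $P\in\{P_2,P_4\}$, write $P(\boldsymbol\sigma)-P(\mathbf M)=\sum_b(\sigma_b-M_b)R_b(\boldsymbol\sigma)$. Here $R_b$ has smaller degree than $P$ in the $b$th variable and no larger degree in the others. Each $\sigma_b$ has degree at most three, and $D\ge4$. So the last property in Theorem \ref{thm:xor} gives
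\[
\pE\,\E(v(z)^\top X)^4=P_4(\mathbf M),\qquad\pE\big[(\|v(z)\|_2^2-1)\,g_0(v(z))\big]=0\ \text{ if }\deg g_0\le D-2 .
\]

Put $\phi(x)=\pE(v(z)^\top x)^4$. This function is convex, since its second derivative in a direction $y$ is $12\,\pE[(v(z)^\top x)^2(v(z)^\top y)^2]\ge0$. Substitute $v=v(z)$ into any identity \eqref{eq:cert} for $Y$, and apply $\pE$. We obtain $\kappa\ge\E\phi(Y)\ge\E\phi(X)=P_4(\mathbf M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sos}]
Take $\gamma=1/3$ and $\theta=c_0/(6D)$ throughout.

(a) We use $k$ blocks with one index each. Block $j$ has the parity graph of order $M_j$ and $\ell_j=\lfloor\theta M_j/180\rfloor$. Put $M_1=\lceil\sqrt{\log p}\,\rceil$. The assumption on $D$ gives $\theta M_1\ge(c_0/6)(\log p)^{0.4}$. By Proposition \ref{prop:blocks}(a), for large $p$ and any $M_j\ge M_1$,
\[
\eta_j\le e^{-aM_j},\qquad 36\le m_j\le16^{M_j}\le e^{3M_j},
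\]
where $a=c_1/D^2$ for an absolute constant $c_1\in(0,1)$.

Set $R=1+\lceil12/a\rceil$, $M_j=M_1R^{j-1}$ and $\beta=a/12$. Let $k$ be the largest integer with $6M_k\le\log p$. Then $\dim V\le\prod_j16^{M_j}\le p$ and, for large $p$,
\[
\frac{\log\log p}{3\log R}\le k\le\log\log p .
\]
Since $\sum_{i<j}M_i\le M_j/(R-1)\le aM_j/12$, we have
\[
4\eta_jm_1\cdots m_{j-1}m_j^\beta\le4e^{-aM_j/2}\le4\exp\{-\tfrac12c_1(\log p)^{0.3}\}\le L
\]
for large $p$. As $1-\beta\le1/(1+\beta)$, Theorem \ref{thm:moments} places the law of $X(V,p)$ in $\cW_p(1+\beta,L)$.

Condition \eqref{eq:error} holds by the bounds on $\theta M_1$ and $k$. Lemma \ref{lem:transfer} gives $\SoS_D(X)\ge1.2^k/4$. Since $\log R$ is at most an absolute multiple of $\log D$, this proves (a).

(b) Use one block, on the parity graph of order $M=\lfloor(\log p)/3\rfloor$, so that $\dim V\le p$. Take all $\ell_j$ equal to a constant $\ell$ with $2\sqrt Q\exp(-\theta\ell/7200)\le0.01$, and take $k=\lfloor\theta M/(180\ell)\rfloor$. Then \eqref{eq:budget} holds, and \eqref{eq:error} holds for large $p$. For $X'=X(V,p)$, inequality \eqref{eq:moments} and Lemma \ref{lem:transfer} give
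\[
\|v^\top X'\|_q\le2\sqrt q\,(1.01)^k\quad(2\le q\le Q,\ \|v\|_2=1),\qquad\SoS_D(X')\ge1.2^k/4 .
\]
Let $\lambda=1.01^{-k}$ and $X=\lambda X'+\sqrt{1-\lambda^2}\,h$, where $h$ is an independent vector of signs. The law of $X$ lies in $\cM_p(Q)$. The polynomial
\[
\E(v^\top X)^4-\lambda^4\E(v^\top X')^4=6\lambda^2(1-\lambda^2)\|v\|_2^4+(1-\lambda^2)^2\E(v^\top h)^4
\]
is a sum of squares. Hence $\SoS_D(X)\ge\lambda^4\SoS_D(X')\ge1.15^k/4$. Since $k$ is of order $\log p$, this proves (b).
\end{proof}

\subsection{Proofs of the Results in Section \ref{sec:test}}

Let $\hat\Sigma_n=n^{-1}\sum_iX_iX_i^\top$ and $\kappa_n=\sup_{\|v\|_2=1}n^{-1}\sum_i(v^\top X_i)^4$. Let $\kappa_n^*\ge\kappa_n$ be the least $\kappa$ for which $\kappa\|v\|_2^4-n^{-1}\sum_i(v^\top X_i)^4$ is a sum of squares. To any fixed accuracy, $\kappa_n^*$ can be computed in polynomial time by semidefinite programming, and $\kappa_n$ can be computed by exhaustive search.

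\begin{lem}\label{lem:sample}
For a statistic $\hat\kappa\ge\kappa_n$, put $\hat\mu=(8\hat\kappa)^{-1/2}$ if $\hat\Sigma_n\succeq I_p/2$, and $\hat\mu=0$ otherwise.
\begin{enumerate}[(i)]
\item For every sample and every $v$, we have $n^{-1}\sum_i|v^\top X_i|\ge\hat\mu\|v\|_2$. Under any law in $\cF_p(\epsilon)$, therefore, $\E\hat\mu\le\epsilon$.
\item There is an absolute constant $C_2$ such that the following holds for $n=p^5$, with probability tending to one uniformly over each class. On $\cW_p(1,1)\cup\cM_p(8)$, we have $\hat\Sigma_n\succeq I_p/2$ and $\kappa_n\le C_2$. On $\cW_p(1,0)$, also $\kappa_n^*\le C_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is \eqref{eq:holder} for the empirical law. For (ii), let $E_n$ be the difference between the sample and population means of $(X\otimes X)(X\otimes X)^\top$. The coordinates have uniformly bounded eighth moments. Thus $\E\|E_n\|_F^2=O(p^4/n)$ and $\E\|\hat\Sigma_n-I_p\|_F^2=O(p^2/n)$, and both tend to zero. When $\|E_n\|_{\op}\le1$, the polynomial $\|v\|_2^4-(v\otimes v)^\top E_n(v\otimes v)$ is a sum of squares. This gives $\kappa_n\le\kappa(X)+1$. On $\cW_p(1,0)$ it also gives $\kappa_n^*\le C_0+1$, by Theorem \ref{thm:dhpt}.
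\end{proof}

The lower bounds use the quasi-linear PCP theorem in the following form.

\begin{thm}[\citealp{Din07,BS08}]\label{thm:pcp}
There are absolute constants $\gamma\in(0,1)$ and $C_1$, and a polynomial-time map from 3-CNF formulas with $s$ clauses to 3-CNF formulas with $M$ clauses, where $s\le M\le s(\log s)^{C_1}$ for large $s$. Satisfiable formulas are mapped to satisfiable ones. Unsatisfiable formulas are mapped to formulas in which at most $(1-\gamma)M$ clauses can be satisfied simultaneously.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:test}]
(a) Put $\mu_0=\{8(C_2+1)\}^{-1/2}$. Take $\hat\kappa\in[\kappa_n^*,\kappa_n^*+1]$ for the first claim and $\hat\kappa\in[\kappa_n,\kappa_n+1]$ for the second. Declare the law fragile if $\hat\mu<\mu_0$. By Lemma \ref{lem:sample} and Markov's inequality, this works with $\epsilon_0=\mu_0/3$.

\smallskip\noindent\emph{The reduction for (b) and (c).}
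Given a formula with $s$ clauses, apply Theorem \ref{thm:pcp}. Form the usual graph $G$ whose vertices are the occurrences of literals. Two occurrences are adjacent if they lie in the same clause or negate each other. Then $M\le N\le3M$, and $\iota(G)$ is the largest number of simultaneously satisfiable clauses. So $\iota(G)=M$ in the satisfiable case, and $\iota(G)\le(1-\gamma)M$ otherwise.

Put
\[
t=\lceil(\log M)^{1+C_1/2}\rceil,\qquad\theta=1/(1+t^2),\qquad p=\lceil M^{3\theta M}\rceil .
\]
Then $\log p=O(M/(\log M)^{C_1+1})=o(s)$. We use one block on $G$. By \eqref{eq:budget}, its arrays have at most $(N+1)^{2.1\theta M}\le p$ entries for large $M$.

Taking $F$ in \eqref{eq:V} to be the indicator of one admissible independent set, and normalizing, gives an orthonormal basis of $V$. Since $w(T)=t^{-|T|}$, each coordinate of $X=X(V,p)$ is a signed square root of an explicit rational number. Hence independent copies of $X$ can be generated, to polynomially many digits, in time $p^{O(1)}$.

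Any polynomial-time test can therefore be run on such data in time $p^{O(1)}=2^{o(s)}$. To contradict ETH, it remains to choose $k$ and the $\ell_j$ so that the law of $X$ is in the light-tailed class for unsatisfiable formulas and in the fragile class for satisfiable ones.

(b) Fix $k$ with $2\cdot0.9^k\le\epsilon$, and let $\ell_j=\lceil M^{j/(k+1)}\rceil$. Conditions \eqref{eq:budget} and \eqref{eq:error} hold for large $M$. If the formula is satisfiable, $V$ contains $v_I$ for an independent set $I$ of size $M$. By Proposition \ref{prop:blocks}(b), the law lies in $\cF_p(\epsilon)$.

Otherwise $V$ is spread, with $\log(1/\eta_j)$ of order $\theta M^{j/(k+1)}$. On the other hand,
\[
\log(m_1\cdots m_{j-1})=O\big(M^{(j-1)/(k+1)}\log M\big).
\]
Since $1/\theta$ is polylogarithmic in $M$, condition \eqref{eq:scales} holds with $\beta=0$ for large $M$. By Theorem \ref{thm:moments}, the law lies in $\cW_p(1,L)$.

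(c) Take all $\ell_j=\lceil1600(\log M)/(\gamma^2\theta)\rceil$ and $k=\lfloor\theta^2M/(\log M)^2\rfloor$. Again \eqref{eq:budget} and \eqref{eq:error} hold for large $M$. In the unsatisfiable case $\eta_j\le M^{-2}$. The product in \eqref{eq:moments} is then at most $(1+2\sqrt Q/M^2)^M\le2$ for $q\le Q$, so the law lies in $\cM_p(Q)$.

In the satisfiable case the law lies in $\cF_p(2\cdot0.9^k)$. Now $k/\log p$ is of order $(\log M)^{-C_1-5}$, and $\log\log p\sim\log M$. So $2\cdot0.9^k\le\epsilon_p$ for large $M$, with $C=C_1+6$.

(d) Let $\mathbf X$ have rows $X_1^\top,\ldots,X_n^\top$ with $n=p^5$, so that $\kappa_n=\|\mathbf X\|_{2\to4}^4/n$. An approximation within a factor $\Gamma=\epsilon_p^{-1/5}$ yields $\hat\kappa\in[\kappa_n,\Gamma^8\kappa_n]$. By repetition, we may take the failure probability of the algorithm to be $o(1)$. On $\cM_p(8)$, Lemma \ref{lem:sample} then gives $\hat\mu\ge(8C_2)^{-1/2}\epsilon_p^{4/5}$ with probability tending to one. On $\cF_p(\epsilon_p)$, this event has probability tending to zero. This contradicts (c).
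\end{proof}

\subsection{Proofs of the Results in Section \ref{sec:reg}}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
(a), (b) Let $\hat\beta$ minimize $\sum_i|Y_i-X_i^\top\beta|$. Put $\Delta=\hat\beta-\beta_0$ and $O=\{i:o_i\ne0\}$. Comparing the objective at $\hat\beta$ and at $\beta_0$, and using the triangle inequality, gives
\[
\sum_{i=1}^n|X_i^\top\Delta|-2\sum_{i\in O}|X_i^\top\Delta|\le2\sum_{i=1}^n|\varepsilon_i| .
\]
By Lemma \ref{lem:sample}(i) and H\"older's inequality, the left side is at least $n(\hat\mu-2\epsilon^{3/4}\hat\kappa^{1/4})\|\Delta\|_2$. By Markov's inequality, the right side is at most $40n$ with probability at least $0.95$. Hence
\[
\hat r=40\big/\big(\hat\mu-2\epsilon^{3/4}\hat\kappa^{1/4}\big)_+
\]
is an honest radius. Choose $\hat\kappa$ in the two ways used for Theorem \ref{thm:test}(a). Choose $\epsilon_1$ so that $2\epsilon_1^{3/4}(C_2+1)^{1/4}\le\mu_0/2$. By Lemma \ref{lem:sample}(ii), $\hat r\le80/\mu_0$ with probability tending to one on the respective classes.

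(c) Suppose that an honest polynomial-time procedure is informative on $\cW_p(1,L)$, with constant $R>0$. Given $X_1,\ldots,X_n$, generate independent $N(0,1)$ responses $Y_i$ and run the procedure. Declare the law fragile if $\hat r>R$. On $\cW_p(1,L)$, this test errs with probability at most $0.05$.

Suppose instead that $\E|v^\top X|\le\epsilon/(60R)$ for a unit vector $v$, and put $\beta_1=3Rv$. Given the design, couple each $Y_i$ maximally with $Y_i'\sim N(X_i^\top\beta_1,1)$, independently over $i$. Then $\Prob(Y_i\ne Y_i'\mid X_i)\le|X_i^\top\beta_1|$. The expected number of disagreements is at most $\epsilon n/20$, so there are at most $\epsilon n$ of them with probability at least $0.95$.

Under the parameter $\beta_1$, consider the contamination that replaces $Y'$ by $Y$ on this event and does nothing otherwise. Honesty shows that the ball computed from $Y$ contains $\beta_1$ with probability at least $0.9$. It also contains $0$ with probability at least $0.95$. Hence $\hat r\ge3R/2$ with probability at least $0.85$. The test thus distinguishes $\cW_p(1,L)$ from $\cF_p(\epsilon/(60R))$, contradicting Theorem \ref{thm:test}(b).
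\end{proof}

\end{document}
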